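\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{defi}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Analytic almost periodicity for the KdV equation]{A necessary and sufficient condition for analytic almost periodicity in time of solutions of the KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

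\begin{abstract}
Binder, Damanik, Goldstein and Lukic proved that small analytic quasiperiodic data with Diophantine frequency give KdV solutions which are uniformly analytic and almost periodic in time. We find the exact range of this conclusion. For data of any size and with any number of frequencies, it holds if and only if the associated Schr\"odinger operator is subcritical. In every other case, including the critical one, all analytic norms of the solution grow faster than any power of time. In particular, a polynomial bound on one analytic norm, along one sequence of times tending to infinity, forces almost periodicity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the long time behavior of real solutions of
\begin{equation}\label{KdV}
\partial_t u-6u\partial_x u+\partial_x^3u=0,\qquad u(x,0)=V(x).
\end{equation}
Smooth periodic data evolve almost periodically in time \cite{MT}, and Deift \cite{De} asked whether almost periodic data do the same. Binder--Damanik--Goldstein--Lukic \cite{BDGL} proved this when the operator $H_V=-\partial_x^2+V$ has sufficiently thick absolutely continuous spectrum. Eichinger--VandenBoom--Yuditskii \cite{EVY} relaxed the thickness conditions. Some hypothesis is needed: Chapouto--Killip--Vi\c san \cite{CKV}, who also proved uniqueness of bounded solutions, found data that lose spatial almost periodicity, and \cite{LP} gives smooth limit-periodic data for which almost periodicity in time fails.

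We consider $V(x)=F(x\omega)$, where $F:\T^\nu\to\R$ is real analytic, $\T=\R/2\pi\Z$, and
\begin{equation}\label{dioph}
|k\cdot\omega|\ge a_0|k|^{-b_0},\qquad k\in\Z^\nu\setminus\{0\},
\end{equation}
for some $a_0,b_0>0$. Here $|k|=\sum|k_j|$. For $y\in\R^\nu$ we put $|y|=\max|y_j|$, and $\T^\nu_r$ is the complex strip $|\Im\theta|<r$.

\begin{defi}
$\cP(\omega,K,\kappa)$ is the set of real functions $\sum_k c(k)e^{ik\cdot\omega x}$ with $|c(k)|\le Ke^{-\kappa|k|}$, with the metric of $L^\infty(\R)$.
\end{defi}

The main theorem of \cite{BDGL} says that if $V\in\cP(\omega,\ve,\kappa_0)$ and $\ve$ is small, then the solution is almost periodic in $t$ with values in $\cP(\omega,\sqrt{4\ve},\kappa_0/4)$. Its authors ask how far this persists as the coupling grows, and they propose the subcritical regime of Avila \cite{Av1} as the goal. We show that this regime is exactly where the conclusion holds.

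Let $S$ be the spectrum of $H_V$. For $z\in\C$ and $\theta$ in a strip to which $F$ extends, define
\[
\partial_xA_x(\theta,z)=\begin{pmatrix}0&1\\F(\theta+x\omega)-z&0\end{pmatrix}A_x(\theta,z),\qquad A_0=I.
\]
Write $\av\varphi_y$ for the mean of $\varphi$ over the torus $\Im\theta=y$, and $\av\varphi=\av\varphi_0$. The Lyapunov exponent is
\[
L(z,y)=\lim_{x\to\infty}x^{-1}\av{\log\|A_x(\cdot,z)\|}_y,\qquad L(z)=L(z,0).
\]

\begin{defi}
$V$ is subcritical if there is $r>0$ such that $L(E,y)=0$ for all $E\in S$ and $|y|<r$.
\end{defi}

\begin{theorem}\label{T1}
Let $\nu\ge1$, let $\omega$ obey \eqref{dioph}, and let $V(x)=F(x\omega)$ with $F$ real analytic. The following are equivalent.
\begin{enumerate}[(i)]
\item $V$ is subcritical.
\item There are $K,\kappa>0$, a finite or countable set $J$, a continuous map $\mathcal M:\T^J\to\cP(\omega,K,\kappa)$, and $\alpha\in\T^J$, $\zeta\in\R^J$, such that $u(\cdot,t)=\mathcal M(\alpha+\zeta t)$ solves \eqref{KdV}.
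\item Problem \eqref{KdV} has a solution $u(x,t)=U(x\omega,t)$ with $U\in C^\infty(\T^\nu\times[0,\infty))$, and there are $p,\kappa>0$ and $t_n\to\infty$ such that $u(\cdot,t_n)\in\cP(\omega,t_n^p,\kappa)$.
\end{enumerate}
\end{theorem}

By Wang \cite[Theorem 1.5]{W}, every smooth $F$ has a global smooth evolution $U$. Together with the symmetry $u(x,t)\mapsto u(-x,-t)$, this turns Theorem~\ref{T1} into a dichotomy. It is our only use of \cite{W}.

\begin{coro}
If $V$ is subcritical, the solution is almost periodic in the sense of (ii). Otherwise, for all $p,\kappa>0$,
\[
\lim_{t\to\pm\infty}|t|^{-p}\sup_k e^{\kappa|k|}|\widehat U(k,t)|=\infty,
\]
where the supremum may be infinite.
\end{coro}

Both alternatives occur for large data. The first contains the small data of \cite{BDGL} and all finite gap potentials whose frequency vector obeys \eqref{dioph}. The second contains every $V$ with $L(E)>0$ at some $E\in S$, such as the examples of \cite{FSW}. It also contains the critical data, for which $L$ vanishes on $S$ but subcriticality fails. For two frequencies, our condition agrees with Avila's pointwise one.

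\begin{theorem}\label{T2}
In the setting of Theorem~\ref{T1}, let $\nu=2$. Then (ii) holds if and only if, for each $E\in S$, the function $L(E,\cdot)$ vanishes near $0$. The set of $\lambda\in\R$ for which (ii) holds with initial data $\lambda V$ is open.
\end{theorem}

Thus, if (ii) fails for some positive coupling, there is a first such coupling, and superpolynomial growth already occurs there.

The principal contribution of this paper is the implication (iii)$\Rightarrow$(i), which derives spectral information from the behavior of a single solution. For (i)$\Rightarrow$(ii), the closest earlier work is that of Leguil--You--Zhao--Zhou \cite{LYZZ}. They used Avila's almost reducibility theorem to prove almost periodicity for the Toda lattice with subcritical one-frequency data. For small data, homogeneity of $S$ and uniform analyticity of the isospectral torus are due to Damanik--Goldstein--Lukic \cite{DGL1,DGL2}; see also \cite{BDGL2}. We include a direct proof of (i)$\Rightarrow$(ii) for every $\nu$. Our constants $K,\kappa$ are not explicit.

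Theorem~\ref{T1} concerns almost periodicity with a uniform analytic bound, as in \cite[Theorem 1]{BDGL}. We do not decide whether a solution in the second alternative can still be almost periodic in the norm of $L^\infty(\R)$ alone.

The idea behind (iii)$\Rightarrow$(i) is as follows. For each nonreal $z$, solutions of the Lax pair have no exponential growth along one line $x=v(z)t$. The function $v$ is a complex version of the effective velocity in a soliton gas \cite{El}. Under (iii), this line stays the same at complex phases, and the growth rate along $x=wt$ equals $|w-v(z)|L(z,y)$. That expression must be plurisubharmonic for every $w$. Since $v$ is not constant, $L$ cannot depend on $y$.

Section~\ref{s2} collects estimates on transfer matrices, and Section~\ref{s3} proves (iii)$\Rightarrow$(i). Sections~\ref{s4} and~\ref{s5} treat the spectrum and the isospectral torus of a subcritical potential and complete the proof of Theorem~\ref{T1}. Theorem~\ref{T2} is proved in Section~\ref{s6}.

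\section{Transfer Matrices at Complex Phases}\label{s2}

In this section, we prove versions of the large deviation and convergence estimates of Bourgain--Goldstein \cite{BG} and Goldstein--Schlag \cite{GS}, with polynomial dependence on the size of the potential.

We use the following standard facts. The mean and the maximum of a plurisubharmonic function over $\Im\theta=y$ are convex in $y$, and $L(z,\Im\theta)$ is plurisubharmonic in $(z,\theta)$. If $\|A_x\|$ grows exponentially and uniformly on a torus, the cocycle is uniformly hyperbolic there, and its stable and unstable lines are holomorphic in $\theta$ nearby. On the real torus, this happens exactly for $z\notin S$ \cite{J}. Finally, where $F$ is bounded, diagonalizing the free equation gives
\begin{equation}\label{asym}
L(z,y)=|\Im\sqrt z|+O(|z|^{-1/2}),\qquad |z|\ge1.
\end{equation}

By \eqref{dioph}, there is $b\ge1$ such that, with $T(\varrho)=C\varrho^{-b}$, the segment $\{x\omega:|x|\le T(\varrho)\}$ is $\varrho/2$-dense in $\T^\nu$ for $0<\varrho\le1$. Set $\sigma=1/(2b+1)$. We call $\varphi$ \emph{$K$-Lipschitz along the flow} if $|\varphi(\theta+x\omega)-\varphi(\theta)|\le K|x|$ for real $x$. In the next two lemmas, $\varphi=\log\|\Phi\|$ for a holomorphic matrix function $\Phi$ with $\|\Phi\|\ge1$. Throughout the section, $r''<r'<r$, and constants may depend on these radii and on $\omega$.

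\begin{lemma}\label{dev}
Let $M=\max_{\Im\theta=y}\varphi$. Suppose that $\varphi\le M+D$ for $|\Im\theta-y|<4\varrho$, and that $|\varphi(\theta+x\omega)-\varphi(\theta)|\le G$ for $\Im\theta=y$ and $|x|\le T(\varrho)$. Then, for $\lambda\ge1$, the subset of the torus $\Im\theta=y$ where $\varphi<M-G-\lambda D$ has measure at most $Ce^{-c\lambda}$.
\end{lemma}

\begin{proof}
Let the maximum be attained at $\theta_0$. For a Euclidean unit vector $e\in\R^\nu$, the function $s\mapsto\varphi(\theta_0+s\varrho e)-M$ is subharmonic and at most $D$ in the disc $|s|<4$, and it vanishes at $0$. By Cartan's estimate, it is at least $-\lambda D$ on $[-1,1]$ outside a set of length $Ce^{-c\lambda}$. Integrating over $e$, we get $\varphi\ge M-\lambda D$ on the real ball of radius $\varrho$ about $\theta_0$, outside a set of measure $C\varrho^\nu e^{-c\lambda}$. The torus is covered by $C\varrho^{-\nu}$ translates of this ball by vectors $x\omega$ with $|x|\le T(\varrho)$.
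\end{proof}

\begin{lemma}\label{ldt}
Let $K,N\ge1$. Suppose that on $\T^\nu_r$ the function $\varphi$ is at most $KN$ and is $K$-Lipschitz along the flow. On each torus $\Im\theta=y$ with $|y|\le r'$, we have $\varphi\le\av\varphi_y+CKN^{1-\sigma}$ everywhere, and $\varphi\ge\av\varphi_y-CKN^{1-\sigma}$ outside a set of measure $Ce^{-cN^\sigma}$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{dev} with $\varrho=cN^{-2\sigma}$ and $\lambda=N^\sigma$. We may take $G=CKN^{1-\sigma}$ and, by convexity of the maximum, $D=CKN\varrho$. This gives the lower bound with $M$ in place of the mean. Integrating it, and using $0\le\varphi\le KN$, gives $M\le\av\varphi_y+CKN^{1-\sigma}$.
\end{proof}

\begin{lemma}\label{rate}
Let $K\ge1$, $|F|\le K$ on $\T^\nu_r$, $|z|\le K$, $|y|\le r'$ and $\ell:=L(z,y)\ge1/K$. Put $M_x=\av{\log\|A_x\|}_y$. There is an exponent $a$, depending only on $\omega$, such that $M_N\le N\ell+CK^a$ for $N=1,2,4,\dots$. Consequently,
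\[
0\le M_x-|x|\ell\le CK^a\log(2+|x|),\qquad x\in\R.
\]
\end{lemma}

\begin{proof}
We use the avalanche principle \cite{GS} for four matrices $g_j\in\mathrm{SL}(2,\C)$. It says that if $\mu$ is large, $\|g_j\|\ge\mu$ and $\|g_{j+1}g_j\|>\mu^{-1/2}\|g_{j+1}\|\|g_j\|$, then
\[
\Big|\log\|g_4g_3g_2g_1\|+\log\|g_2\|+\log\|g_3\|-\sum_{j=1}^3\log\|g_{j+1}g_j\|\Big|\le C/\mu.
\]
Let $N$ be dyadic and $\beta_N=2M_N-M_{2N}\ge0$. Note that $N/K\le M_N\le CKN$. Suppose that $N\ge N_0:=C_0K^{2/\sigma}$, with $C_0$ large, and that $\beta_N\le M_N/10$. The deviations in Lemma~\ref{ldt} at lengths $N$ and $2N$ are then at most $M_N/100$. So, outside a set of measure $Ce^{-cN^\sigma}$, the principle applies to four consecutive blocks of length $N$, with $\log\mu=M_N/2$. Taking means,
\[
|\beta_{2N}-\beta_N|=|M_{4N}+2M_N-3M_{2N}|\le Ce^{-N/(2K)}+CKNe^{-cN^\sigma}\le1/N.
\]
Since $M_{2N}\ge1.9M_N$, it follows that $\beta_{2N}\le M_{2N}/10$, and the argument can be iterated.

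If instead $\beta_N>M_N/10$, doubling $N$ multiplies $M_N/N$ by at most $0.95$. This ratio stays in $[1/K,CK]$, so the iteration starts at some $N\le N_0(CK^2)^{14}$. Hence $\sup_N\beta_N\le CK^a$. The first claim follows from $M_N-N\ell=\sum_{j\ge0}2^{-j-1}\beta_{2^jN}$. The second follows from subadditivity and the binary expansion of $|x|$.
\end{proof}

\begin{lemma}\label{poisson}
If $\varphi$ is continuous, plurisubharmonic and $K$-Lipschitz along the flow on $\T^\nu_r$, then $\varphi\le\max_{|y|\le r'}\av\varphi_y+CK$ on $\T^\nu_{r''}$.
\end{lemma}

\begin{proof}
Let $\delta=r'-r''$. In each variable, majorize $\varphi$ by its Poisson integral in the strip of half-width $\delta$ centered at the given point. This bounds $\varphi$ on the torus $y$ by an average of convolutions over the $2^\nu$ tori $y+(\pm\delta,\dots,\pm\delta)$, with Fourier multiplier $\prod_j(\cosh\delta k_j)^{-1}$. On each of these tori, $|\widehat\varphi(k)|\le K/|k\cdot\omega|$ for $k\ne0$. By \eqref{dioph}, these modes contribute at most $CK$.
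\end{proof}

For one-frequency cocycles, the next statement is due to Avila \cite{Av1}.

\begin{prop}\label{UH}
If $L(z,y)=\ell>0$ for all $|y|<r$, then the cocycle at $z$ is uniformly hyperbolic on each of these tori. In particular, $z\notin S$.
\end{prop}

\begin{proof}
By Lemmas~\ref{rate} and~\ref{poisson}, the functions $e^{-N\ell}A_N$, with $N$ dyadic, form a normal family on $\T^\nu_r$. Let $\Phi$ be a limit as $N\to\infty$. On every torus, $\max\|\Phi\|\ge1$, because $M_N\ge N\ell$. Also $\|\Phi(\theta+x\omega)\|\le e^{C|x|}\|\Phi(\theta)\|$. Since orbits are dense in each torus, $\Phi$ has no zeros. Thus, on a given torus, $\|A_N\|\ge ce^{N\ell}$ for all dyadic $N$. Lemma~\ref{ldt} gives $\|A_x\|\le e^{x\ell+o(x)}$ there. Choosing $N\in[x,2x)$, we obtain uniformly
\[
\|A_x(\theta)\|\ge\|A_N(\theta)\|/\|A_{N-x}(\theta+x\omega)\|\ge e^{x\ell-o(x)}.\qedhere
\]
\end{proof}

\section{From the KdV Flow to Subcriticality}\label{s3}

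In this section, we prove the main implication.

\begin{prop}\label{converse}
Condition (iii) of Theorem~\ref{T1} implies that $V$ is subcritical.
\end{prop}

Using the symmetry $u\mapsto u(x+6ct,t)+c$, we may assume $\inf S>0$. Put $\cD=\C\setminus[0,\infty)$. On functions of $\theta$, derivatives in $x$ are understood as $\omega\cdot\nabla_\theta$. The means $\av U$, $\av{U^2}$ and $\av{\frac12U_x^2+U^3}$ are conserved.

Let $A^t_x$ be the transfer matrix of $U(\cdot,t)$. For real $\theta$, define $B_t(\theta,z)$ by
\[
\partial_tB_t=\begin{pmatrix}-U_x&2U+4z\\(2U+4z)(U-z)-U_{xx}&U_x\end{pmatrix}B_t,\qquad B_0=I.
\]
It is entire in $z$ and has determinant one. The zero curvature form of \eqref{KdV} is
\begin{equation}\label{zc}
\Gamma_X(\theta):=B_t(\theta+X\omega)A_X(\theta)=A^t_X(\theta)B_t(\theta),\qquad X\in\R.
\end{equation}
Hence $S$ and $L(z)$ do not depend on $t$, and $B_t$ maps stable and unstable lines to stable and unstable lines.

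For $z\in\cD$, let $m_\pm^t(\theta,z)=\psi_\pm'(0)/\psi_\pm(0)$, where $\psi_\pm$ are the solutions for the potential $U(\theta+x\omega,t)$ that decay at $\pm\infty$. These functions are finite, since the half-line Dirichlet operators are positive. They satisfy $m_x+m^2=U-z$ and $\Re\av{m_\pm^t}=\mp L(z)$. Moreover,
\begin{equation}\label{cpm}
B_t\binom1{m^0_\pm}=e^{c_\pm}\binom1{m^t_\pm},\qquad c_\pm=\int_0^t\big((2U+4z)m^{t'}_\pm-U_x\big)\,dt'.
\end{equation}
Define the harmonic function $\Lambda_t(z)=t^{-1}\Re\av{c_-}$ on $\cD$. For real $z=E\le-1$, we have $\av{m_-^2}=\av U-E$. The Cauchy--Schwarz inequality therefore gives, uniformly in $t$,
\begin{equation}\label{disp}
\Lambda_t(E)=4EL(E)+O(|E|^{1/2}).
\end{equation}

\begin{lemma}\label{real}
For $t\ge1$ and $z\in\C$, we have $\av{\log\|B_t(\cdot,z)\|}\le Ct(1+|z|)^2$.
\end{lemma}

\begin{proof}
We use the Miura substitution $U=m_x+m^2$, with $m=m_+^t(\cdot,0)$. It gives $\av{m^2}=\av U$ and
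\[
\av{\tfrac12U_x^2+U^3}=\av{\tfrac12m_{xx}^2+5m^2m_x^2+m^6}.
\]
Since $U_x=m_{xx}+2mm_x$, the mean $\av{U_x^2}$ is bounded in time. Let $G_t=\left(\begin{smallmatrix}1&0\\m&1\end{smallmatrix}\right)$. At $z=0$, the matrix $G_t^{-1}B_tG_0$ is upper triangular. For general $z$, its generator is therefore
\[
\begin{pmatrix}2Um-U_x&2U\\0&U_x-2Um\end{pmatrix}
+z\begin{pmatrix}4m&4\\2U-4m^2-4z&-4m\end{pmatrix}.
\]
The norm of this matrix has mean at most $C(1+|z|)^2$. Apply Gronwall's inequality, and note that $\av{\log\|G_t\|}\le C$.
\end{proof}

From now on, $t$ is a large member of the sequence $t_n$. Interpolate the bound in (iii) with $|\widehat U(k,t)|\le C$. For any $\ve>0$, this gives $r>0$ such that
\begin{equation}\label{K}
|F|,\ |U(\cdot,t)|\le K:=t^\ve\quad\text{on }\T^\nu_{5r}.
\end{equation}
Below, $a$ denotes various exponents that depend only on $\omega$, and $O(\cE)$ stands for $O(K^at^{1-\sigma})$. Only finitely many exponents occur, and we fix $\ve$ so small that each $O(\cE)$ is $o(t)$. Implied constants may depend on $V$, on $r$, and on a compact set $Z\subset\cD$, but not on $t$. Let $\Delta$ be the disc $|z+4K|\le K$.

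\begin{lemma}\label{diagon}
Suppose that either $z\in Z$ and $s=c/K$ with $c$ small, or $z\in\Delta$ and $s=r$. Then $B_t(\cdot,z)$ extends holomorphically to $\T^\nu_{4s}$. On that strip, uniformly in $X\in\R$,
\begin{equation}\label{lin}
\log\|\Gamma_X(\theta,z)\|=|t\Lambda_t(z)+XL(z)|+O(K^a).
\end{equation}
In particular, $|\Lambda_t(z)|\le C(1+|z|)^2$ for these $z$.
\end{lemma}

\begin{proof}
Consider the potentials at times $0$ and $t$ with phase in $\T^\nu_{5s}$. In the first case, compare them with the potentials with phase $\Re\theta$; in the second, with zero. By \eqref{K}, the difference is at most $\frac12\dist(z,[0,\infty))$. The Neumann series shows that the resolvents at $z$, on the line and on the two half-lines with Dirichlet condition, are holomorphic in $\theta$ and have norm $O(1)$. So $m_\pm$ and the diagonal Green's function $(m_--m_+)^{-1}$ are holomorphic on $\T^\nu_{5s}$, and they are $O(K^a)$ by elliptic estimates.

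Solve $\partial_xg_\pm=m_\pm-\av{m_\pm}$ with $\av{g_\pm}=0$. By \eqref{dioph}, $g_\pm=O(K^a)$ on $\T^\nu_{4s}$. At each of the two times, set
\[
Y=\begin{pmatrix}1&1\\m_-&m_+\end{pmatrix}\diag(e^{g_-},e^{g_+}).
\]
Then $\log\|Y^{\pm1}\|=O(K^a)$ and
\[
A_X(\theta)=Y_0(\theta+X\omega)\diag(e^{X\av{m^0_-}},e^{X\av{m^0_+}})Y_0(\theta)^{-1}.
\]
On the real torus, \eqref{zc} and \eqref{cpm} give $\partial_xc_\pm=m^t_\pm-m^0_\pm$. Hence $\av{m^t_\pm}=\av{m^0_\pm}$, and $c_\pm-g^t_\pm+g^0_\pm$ is constant. That is,
\[
B_t=Y_t\diag(e^{\av{c_-}},e^{\av{c_+}})Y_0^{-1}.
\]
This formula provides the extension. Taking determinants gives $\Re\av{c_+}=-t\Lambda_t+O(K^a)$, and \eqref{lin} follows. For the last claim, take $X=0$ and use Lemma~\ref{real}.
\end{proof}

We have assumed no analyticity at times between $0$ and $t$. Nevertheless, $B_t$ is analytic in a fixed strip for all $z$. The argument is that of Bernstein's theorem on separately analytic functions.

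\begin{lemma}\label{ext}
$B_t$ extends holomorphically to $\T^\nu_{4r}\times\C$, where \eqref{zc} remains valid. For $|z|\le K$, we have $\log\|B_t\|=O(tK^a)$ on $\T^\nu_{2r}$.
\end{lemma}

\begin{proof}
On the annulus $K\le|z+4K|\le R$, let $\chi_R$ be the harmonic function equal to $1$ on the inner circle and $0$ on the outer one. The Fourier coefficients $\widehat B_t(k,z)$ are entire in $z$. They are at most $C_te^{-4r|k|}$ on $\Delta$, and at most $C_{t,R}$ on the outer circle. By the three circles theorem, they are at most $C_{t,R}e^{-4r\chi_R(z)|k|}$ on the annulus. Since $\chi_R\to1$ locally uniformly as $R\to\infty$, the extension exists.

Now take $R=125K$ and $|y|<4r$. Locally, $\chi_R$ is the imaginary part of a holomorphic function, so
\[
z\mapsto\av{\log\|B_t(\cdot,z)\|}_{\chi_R(z)y}
\]
is subharmonic on the annulus. It is $O(tK^a)$ on the outer circle by Lemma~\ref{real}, and on the inner circle by Lemma~\ref{diagon}. For $|z|\le K$, we have $\chi_R(z)\ge2/3$. Hence $\av{\log\|B_t\|}_{y'}=O(tK^a)$ for $|y'|<8r/3$. As $\log\|B_t\|\ge0$, the sub-mean value inequality gives the pointwise bound.
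\end{proof}

The next lemma identifies the growth rate in every direction of the $(x,t)$-plane. It does not assume uniform hyperbolicity at the complex phase.

\begin{lemma}\label{tree}
For each $w\in\R$, uniformly in $z\in Z$ and $|y|\le r$,
\[
t^{-1}\av{\log\|\Gamma_{wt}(\cdot,z)\|}_y=\Big|w+\frac{\Lambda_t(z)}{L(z)}\Big|\,L(z,y)+o(1).
\]
\end{lemma}

\begin{proof}
Put $f(X)=\av{\log\|\Gamma_X\|}_y$ and $\ell=L(z,y)$. The function $L(z,\cdot)$ is convex, and it is constant near $0$ by \eqref{lin}. So $c\le L(z)\le\ell\le C$. By Lemma~\ref{ext}, $\ell$ is also the exponent of $A^t$ on the torus $y$.

On $\mathrm{SL}(2,\C)$, let $d(g,g')=\log\|g'g^{-1}\|$. This is half the distance between the corresponding points of hyperbolic three-space. Any four matrices therefore satisfy Gromov's inequality
\begin{equation}\label{four}
d_{12}+d_{34}\le\max(d_{13}+d_{24},\,d_{14}+d_{23})+C.
\end{equation}
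We apply it to the matrices $A_X(\theta)$ and $\Gamma_X(\theta)$ with $X=O(tK^a)$. Let $\bar d$ denote the mean of $d$ over $\Im\theta=y$. By \eqref{zc} and Lemma~\ref{rate},
\begin{gather*}
\bar d(A_X,A_{X'})=|X-X'|\ell+O(\cE),\qquad \bar d(\Gamma_X,\Gamma_{X'})=|X-X'|\ell+O(\cE),\\
\bar d(A_X,\Gamma_{X'})=f(X'-X).
\end{gather*}
As a function of $\theta\in\T^\nu_{2r}$, each of these distances is $O(tK^a)$ by Lemma~\ref{ext}, and is $CK$-Lipschitz along the flow by \eqref{zc}. Lemma~\ref{ldt} with $N=t$ provides a point $\theta$ at which any six given distances are within $O(\cE)$ of their means. Thus $\bar d$ satisfies \eqref{four} with error $O(\cE)$.

Take $s=f(0)/\ell$. The quadruple $A_0,\Gamma_s,A_s,\Gamma_0$ gives
\[
f(s)+f(-s)\le2s\ell+O(\cE).
\]
Choose $X_0\in[-s,s]$ with $(s-X_0)\ell=\min(f(s),2s\ell)$. Then $f(s)\le(s-X_0)\ell+O(\cE)$ and $f(-s)\le(s+X_0)\ell+O(\cE)$. The quadruple $A_{-X_0},\Gamma_0,A_{-s},A_s$ now gives
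\begin{align*}
f(X_0)+2s\ell&\le\max\big(f(s)+(s+X_0)\ell,\ f(-s)+(s-X_0)\ell\big)+O(\cE)\\
&\le2s\ell+O(\cE).
\end{align*}
So $f(X_0)=O(\cE)$. The triangle inequality for $A_0,A_{wt-X_0},\Gamma_{wt}$ yields
\[
f(wt)=|wt-X_0|\ell+O(\cE).
\]

It remains to locate $X_0$. For fixed $X$, the mean of $\log\|\Gamma_X\|$ is convex in $y$, and for $|y|\le c/K$ it is given by \eqref{lin}. Extrapolating by convexity costs a factor $O(K)$ in the error, so $f(X)\ge|t\Lambda_t+XL(z)|-O(K^a)$. Taking $X=X_0$ gives $X_0=-t\Lambda_t(z)/L(z)+O(\cE)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{converse}]
By Lemma~\ref{diagon}, we may pass to a subsequence along which $\Lambda_t$ converges locally uniformly on $\cD$ to a harmonic function $\Lambda$. The function $v=-\Lambda/L(\cdot,0)$ is real analytic on $\cD$. By \eqref{asym} and \eqref{disp}, $v(E)=-4E+O(1)$ as $E\to-\infty$. So $v$ is not constant, and $\nabla v\ne0$ on an open set of full measure. Lemma~\ref{tree} shows that
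\begin{equation}\label{psh}
|w-v(z)|\,L(z,\Im\theta)\quad\text{is plurisubharmonic on }\cD\times\T^\nu_r\text{ for all }w\in\R.
\end{equation}

Write $z=z_1+iz_2$. Fix $\xi\in\R^2$ and an index $j$, and let
\[
\cL=(\partial_{z_1}+\xi_1\partial_{y_j})^2+(\partial_{z_2}+\xi_2\partial_{y_j})^2.
\]
On functions of $(z,\Im\theta)$, this is the Laplacian along a family of parallel complex lines. Thus, with $L=L(z,y)$, the distribution $\mu=\cL L$ is a positive measure. We have
\[
\cL\big((v-w)L\big)=(v-w)\mu+R_\xi,\qquad R_\xi=2\nabla v\cdot(\nabla_zL+\xi\,\partial_{y_j}L)+L\,\Delta_zv.
\]
Let $\delta>0$. By \eqref{psh}, $R_\xi\ge-\delta\mu$ on the open set $w<v<w+\delta$, and $R_\xi\le\delta\mu$ on the open set $w-\delta<v<w$. As $w$ varies, each family of sets covers the domain. Hence $-\delta\mu\le R_\xi\le\delta\mu$ for every $\delta$, and $R_\xi=0$.

Subtracting $R_0$ gives $(\xi\cdot\nabla v)\,\partial_{y_j}L=0$ for all $\xi$ and $j$. So the convex function $L(z,\cdot)$ is constant on $|y|<r$ for almost every $z$. Subharmonic functions that agree almost everywhere are equal, and therefore $L(z,y)=L(z)$ for all $z\in\C$ and $|y|<r$. For $z\in S$, this constant is zero by Proposition~\ref{UH}.
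\end{proof}

\section{Gap Estimates in the Subcritical Regime}\label{s4}

In this section, we assume that $V$ is subcritical and estimate the gaps of $S$. By Johnson--Moser \cite{JM}, the rotation number in each bounded gap is $k\cdot\omega/2$ for a unique $k\in\Z^\nu\setminus\{0\}$. Let $J$ be the set of these labels. We denote the gap by $(E_k^-,E_k^+)$, its length by $\gamma_k$, and the maximum of $L$ on it by $h_k$. The half-line below $S$ has label $0$, and $\eta_{k,l}$ is the distance between gaps $k$ and $l$.

\begin{prop}\label{gaps}
There are $C,c,c_0,b_1>0$ such that, for $k\in J$ and $l\in J\cup\{0\}$ with $l\ne k$,
\begin{equation}\label{gapest}
h_k+\gamma_k\le Ce^{-c|k|},\qquad\eta_{k,l}\ge c_0\max(|k|,|l|)^{-b_1},\qquad\eta_{k,0}\le C|k|^2.
\end{equation}
\end{prop}

Take $r\le1$ as in the definition of subcriticality, with $F$ bounded on $\T^\nu_r$. For $|y|<r$, the function $L(z,y)-L(z)$ is subharmonic off $S$. Its upper limits are nonpositive on $S$ and, by \eqref{asym}, at infinity. So it is nonpositive. A convex function with an interior maximum is constant, and thus $L(z,y)=L(z)$. Note also that $L$ is continuous on $\C$, being nonnegative, upper semicontinuous, zero on $S$ and harmonic elsewhere.

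For $z\notin S$, Proposition~\ref{UH} now gives the projection $P_z(\theta)$ onto the stable line along the unstable line, holomorphic on $\T^\nu_r$.

We need estimates that are uniform at high energy. On the set $L\le1$, we have $|\Im\sqrt z|\le C_0$ by \eqref{asym}. In this section, we write all matrices in the coordinates $(\varkappa\psi,\psi')$, where $\varkappa=\sqrt{z+C_0^2+1}$. This is a holomorphic change with $|\varkappa|\ge1$, and it makes the Hermitian part of the generator bounded. Hence $\log\|A_x\|\le C|x|$ on that set.

The instantaneous growth rates of two unit vectors differ by at most $C$ times the sine of their angle. For the two invariant lines, the sine is $1/\|P_z\|$ and the mean difference is $2L(z)$. Therefore
\begin{equation}\label{angle}
L(z)\le C\av{\|P_z\|^{-1}}_y,\qquad|y|<r.
\end{equation}
We turn this into a uniform bound. The idea of bounding the angle in a strip by a power of the Lyapunov exponent comes from Avila's work on almost reducibility \cite{Av2}.

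\begin{lemma}\label{proj}
There is $s_0$ such that $\|P_z(\theta)\|\le L(z)^{-2}$ whenever $|\Im\theta|\le r/2$ and $0<L(z)\le e^{-s_0}$.
\end{lemma}

\begin{proof}
Let $L(z)=e^{-s}$ with $s\ge1$. For $\rho<r$, put
\[
\mu(\rho)=\max_{|\Im\theta|\le\rho}\log\|P_z\|,\qquad g_\rho(T)=\max_{|\Im\theta|\le\rho,\ |x|\le T}\log\|A_x\|.
\]
The function $\mu$ is convex and nonnegative. Let $0<\ve\le1$ and $\rho+\delta<r$. Apply Lemma~\ref{dev} to $\log\|P_z\|$ on a torus where $\mu(\rho)$ is attained, with $\lambda=C_1s$ and $\varrho=\ve\delta/(4\lambda)$. We may take $G=2g_\rho(T(\varrho))$ and, by convexity, $\lambda D=\ve\mu(\rho+\delta)$. For large $C_1$, the exceptional set contributes at most $L(z)/2$ to the right side of \eqref{angle}. We conclude that
\begin{equation}\label{rec}
\mu(\rho)\le s+C+2g_\rho\big(Cs^b(\ve\delta)^{-b}\big)+\ve\mu(\rho+\delta).
\end{equation}

First use $g_\rho(T)\le CT$ and $\ve=2^{-b-1}$, and iterate \eqref{rec} with $\delta_j=2^{-j-2}(r-\rho)$, $j\ge0$. The remainder tends to zero because $\mu((r+\rho)/2)$ is finite. This gives $\mu(\rho)\le C_\rho s^b$.

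Next we improve the bound on $g_\rho$. The function $\log\|A_xP_z\|$ is $C$-Lipschitz along the flow, and its mean is $\av{\log\|P_z\|}_y-xL(z)$. By Lemma~\ref{poisson}, for $\rho<\rho'<r$,
\begin{equation}\label{AP}
\log\|A_xP_z\|\le\mu(\rho')-xL(z)+C,\qquad|\Im\theta|\le\rho.
\end{equation}
The same holds for $I-P_z$, with $+xL(z)$ on the right. So, for $T\ge e$, $|x|\le T$ and $|\Im\theta|\le r/2$, we have $\log\|A_x\|\le C(\log T)^b$ when $L(z)=1/T$. On the set $L<1/T$, which lies in a half-plane, $\log\|A_x\|$ is bounded and subharmonic in $z$. By the maximum principle, $g_{r/2}(T)\le C(\log T)^b$ whenever $L(z)\le1/T$.

Finally, use \eqref{rec} with $\rho=r/2$, $\delta=r/4$ and $\ve=s^{-b}$. The time that occurs is $Cs^{b(b+1)}$, which is less than $e^s$ for large $s$. Hence $\mu(r/2)\le s+C+C(\log s)^b\le2s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gaps}]
Choose $E$ in gap $k$ with $L(E)=\min(h_k,e^{-s_0})$. For real $\theta$, view the real projection $P=P_E(\theta)$ as the map $\xi\mapsto p\xi+q\bar\xi$ of $\C$, so that
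\[
q=\tfrac12\big(P_{11}-P_{22}+i(P_{12}+P_{21})\big).
\]
Its trace and determinant give $\Re p=1/2$ and $|q|=|p|\ge1/2$. If $e^{i\vartheta}$ spans the stable line, then $q=(1-p)e^{2i\vartheta}$. So $q$ has the same winding vector on $\T^\nu$ as $e^{2i\vartheta}$, namely $\pm k$. The convex function $\av{\log|q|}_y$ therefore has gradient $\mp k$ at $0$. Taking $y$ at a suitable corner of the cube $|y|\le r/2$, we get $e^{r|k|/2}\le CL(E)^{-2}$ from Lemma~\ref{proj}. This proves the bound on $h_k$.

The rotation number at a large energy $E$ is $\sqrt E+O(1)$, so $|E_k^\pm|\le C|k|^2$. The Combes--Thomas estimate $L(E)\ge c\dist(E,S)(1+|E|)^{-1/2}$, used at the midpoint of the gap, gives $\gamma_k\le C|k|h_k$.

The Green's function of $H_V$ at $(x+x',x')$, $x\ge0$, is an entry of $(A_xP_z)(x'\omega)$ divided by $\pm\varkappa$. By \eqref{AP}, Lemma~\ref{proj} and Schur's test, $\|(H_V-z)^{-1}\|\le CL(z)^{-3}$ when $0<L(z)\le e^{-s_0}$. By continuity of $L$, it follows that $L(E+i\eta)\le C\eta^{1/3}$, uniformly for $E\in S$ and small $\eta>0$. Let $dN$ be the density of states. The Thouless formula \cite{AS} gives
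\[
L(E+i\eta)=\frac12\int\log\Big(1+\frac{\eta^2}{(E-E')^2}\Big)dN(E')\ge c\int_{E-\eta}^{E+\eta}dN.
\]
Hence $\eta_{k,l}\ge c\min(1,|(k-l)\cdot\omega|^3)$, and \eqref{dioph} completes the proof.
\end{proof}

\section{Uniform Analyticity on the Isospectral Torus}\label{s5}

In this section, we keep the assumption that $V$ is subcritical and finish the proof of Theorem~\ref{T1}. Let $\cR(S)$ be the set of reflectionless potentials with spectrum $S$, in the sense of Sodin--Yuditskii \cite{SY}. Let $S^N$ be obtained from $S$ by filling in all gaps with $|k|>N$.

We first check that $S$ is homogeneous, arguing as in \cite{DGL1}. By \eqref{gapest}, there is $\ve_0<c_0/2$ such that, for $\ve\le\ve_0$, the gaps with $|l|^{b_1}\ge c_0/(2\ve)$ have total length at most $\ve/2$. For $E\in S$, at most one other gap meets $(E-\ve,E+\ve)$, counting the one labelled $0$. It misses one half of this interval, and in that half $S$ has measure at least $\ve/2$. This proves homogeneity. If $E=E_k^\pm$ and
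\[
\ve\le\rho_k:=\ve_0|k|^{-b_1(\nu+1)},
\]
then the exceptional gap is gap $k$ itself. Thus
\begin{equation}\label{oneside}
|S\cap(E_k^+,E_k^++\ve)|\ge\ve/2,\qquad|S\cap(E_k^--\ve,E_k^-)|\ge\ve/2,\qquad\ve\le\rho_k.
\end{equation}
The absolutely continuous spectrum of $H_V$ is the essential closure of $\{L=0\}$ \cite{Ko,LS}, so it equals $S$.

We use the following result from \cite[Theorem 2, and Sections 4 and 5]{BDGL}. Let $V$ be uniformly almost periodic, with homogeneous spectrum $S$ equal to its absolutely continuous spectrum. Put $C_k^2=(\eta_{k,0}+\gamma_k)\prod_{l\ne k}(1+\gamma_l/\eta_{k,l})$, with indices in $J$. Assume that
\begin{gather*}
\sum_k\big(\gamma_k^{1/2}+(1+\eta_{k,0}^2)\gamma_k\big)<\infty,\qquad\sup_k\gamma_k^{1/2}(1+\eta_{k,0}^{-1})C_k<\infty,\\
\sup_k\sum_{l\ne k}\Big(\frac{\sqrt{\gamma_k\gamma_l}}{\eta_{k,l}}\Big)^p(1+\eta_{k,0})C_k<\infty\quad\text{for }p=\tfrac12,1.
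\end{gather*}
Then there is a homeomorphism $\mathcal M:\T^J\to\cR(S)\subset L^\infty(\R)$ such that \eqref{KdV} is solved by $\mathcal M(\alpha+\zeta t)$ for some $\alpha,\zeta$. Also, each $W\in\cR(S)$ is a locally uniform limit of potentials $W_N\in\cR(S^N)$.

These assumptions hold here. Indeed, \eqref{gapest} gives $\gamma_l/\eta_{k,l}\le C|k|^{b_1}e^{-c|l|/2}$, so $\log C_k\le C\log^{\nu+1}(2+|k|)$. It also gives $\sqrt{\gamma_k\gamma_l}/\eta_{k,l}\le Ce^{-c(|k|+|l|)/4}$. What remains is the following statement.

\begin{prop}\label{torus}
There are $K,\kappa>0$ such that $\cR(S)\subset\cP(\omega,K,\kappa)$.
\end{prop}

We prove it with the Its--Matveev formula \cite[Chapter 3]{BBEIM}, taking the $a$-cycles over the gaps. Let $J_N=\{k\in J:|k|\le N\}$. Every $W_N\in\cR(S^N)$ has the form
\begin{equation}\label{IM}
W_N(x)=c_N-2\partial_x^2\log\Theta_N(\alpha^N+x\delta^N),\qquad\Theta_N(\alpha)=\sum_{n\in\Z^{J_N}}e^{-Q_N(n)+in\cdot\alpha}.
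\end{equation}
Here $\alpha^N$ is real, $\delta^N_k$ is twice the rotation number of $W_N$ in gap $k$, and $Q_N/\pi$ is the quadratic form of the imaginary part of the period matrix.

Let $f_n$ be twice the real part of the integral, taken from $\inf S$, of the holomorphic differential with $a$-periods $n$. It is bounded and harmonic in $\C_+$. On each band of $S^N$ it is a constant integer, and it increases by $n_k$ across gap $k$. The bilinear relations and Douglas's formula give
\begin{equation}\label{Q}
Q_N(n)=\pi\iint_{\C_+}|\nabla f_n|^2=\iint_{E<E'}\frac{|f_n(E)-f_n(E')|^2}{(E-E')^2}\,dE\,dE'.
\end{equation}

\begin{lemma}\label{energy}
There is $\kappa_1>0$, independent of $N$, such that $Q_N(n)\ge2\kappa_1\sum_k|k||n_k|$ for all $n\in\Z^{J_N}$.
\end{lemma}

\begin{proof}
Restrict \eqref{Q} to $E,E'\in S$, where $f_n$ takes integer values. For $j\in\Z$, let $\chi_j$ be the indicator of $\{f_n>j\}$. Then $|f_n(E)-f_n(E')|^2\ge\sum_j|\chi_j(E)-\chi_j(E')|$, and exactly $|n_k|$ of the functions $\chi_j$ jump across gap $k$. Fix $j$, and let $I\subset J_N$ label the gaps across which $\chi_j$ jumps. It suffices to show that $\chi_j$ contributes at least $c\sum_{k\in I}|k|$.

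Call $k\in I$ isolated if $\eta_{k,l}\ge\rho_k$ for all other $l\in I$. If $k$ is not isolated, \eqref{gapest} gives $l\in I$ with $|l|>|k|^{\nu+1}$. So an element $l_*\in I$ of largest norm is isolated, and the sum of $|k|$ over non-isolated $k$ is at most $C|l_*|$. We therefore need only account for the isolated labels.

For isolated $k$, consider the pairs $E,E'\in S$ on opposite sides of gap $k$ and within $\rho_k$ of it. These sets of pairs are disjoint for different $k$, and on them $\chi_j(E)\ne\chi_j(E')$. By \eqref{oneside} and monotonicity of the kernel, the contribution of $k$ is at least
\[
\frac14\int_0^{\rho_k}\!\!\int_0^{\rho_k}\frac{ds\,ds'}{(s+s'+\gamma_k)^2}=\frac14\log\Big(1+\frac{\rho_k^2}{\gamma_k(2\rho_k+\gamma_k)}\Big)\ge c|k|.\qedhere
\]
\end{proof}

Summing geometric series, we obtain, uniformly in $N$,
\begin{equation}\label{sum}
\sum_ne^{-Q_N(n)+\kappa_1\sum|k||n_k|}\le\prod_{k\in J}\frac{1+e^{-\kappa_1|k|}}{1-e^{-\kappa_1|k|}}=:C_2<\infty.
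\end{equation}

\begin{lemma}\label{lower}
There is $c_2>0$ such that $\Theta_N(\alpha)\ge c_2$ for all $N$ and all real $\alpha$.
\end{lemma}

\begin{proof}
We use an inequality of Regev--Stephens-Davidowitz \cite{RS}, and recall its proof. Sorting terms by parity gives
\[
\Theta_N(\alpha+\beta)\Theta_N(\alpha-\beta)=\sum_{p\in\{0,1\}^{J_N}}\vartheta_p(\alpha)\vartheta_p(\beta),
\]
where the functions $\vartheta_p(\alpha)=\sum_{n\equiv p\bmod2}e^{-Q_N(n)/2+in\cdot\alpha}$ are real. Taking $\beta=0$ and applying Cauchy--Schwarz gives $\Theta_N(\alpha)^4\le\Theta_N(2\alpha)\Theta_N(0)^3$.

We have $\Theta_N(0)\ge1$. By \eqref{sum}, there is $j$, independent of $N$, such that $\Theta_N(\alpha)\ge\Theta_N(0)/2$ when $\max|\alpha_k|\le2^{-j}\pi$. Doubling $j$ times gives $\Theta_N\ge2^{-4^j}$ everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{torus}]
Let $W\in\cR(S)$, and take $W_N\to W$ as above. The Lyapunov exponent $L_N$ of $W_N$ vanishes on $S^N$, and $L-L_N$ is bounded, continuous, and harmonic off $S^N$. So $0\le L-L_N\le\sup_{|k|>N}h_k$. The rotation number in gap $k$ is the flux of the gradient of the Lyapunov exponent through a semicircle from $\inf S-1$ to the midpoint of the gap. Hence $\delta^N_k\to k\cdot\omega$.

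Pass to a subsequence along which $e^{-Q_N(n)+in\cdot\alpha^N}$ has a limit $a_n$ for each finitely supported $n\in\Z^J$, and set
\[
\tau(\theta)=\sum_na_n\exp\Big(i\sum_kn_k\,k\cdot\theta\Big).
\]
By \eqref{sum}, $\tau$ is holomorphic and bounded by $C_2$ on $\T^\nu_{\kappa_1}$. By dominated convergence, $\Theta_N(\alpha^N+x\delta^N)\to\tau(x\omega)$ locally uniformly. So $\tau\ge c_2$ on $\T^\nu$, and $\Re\tau\ge c_2/2$ on a smaller strip independent of $W$. Taking distributional limits in \eqref{IM} gives
\[
W(x)=c_W-2\partial_x^2\log\tau(x\omega).
\]
The constant $c_W$ is the mean of $W$, which is bounded on the compact set $\cR(S)$. Cauchy's estimates complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The result quoted from \cite{BDGL} and Proposition~\ref{torus} give (i)$\Rightarrow$(ii). Under (ii), the map $t\mapsto U(\cdot,t)$ is continuous into every $C^j(\T^\nu)$. The equation then shows that $U$ is smooth, so (iii) holds. Proposition~\ref{converse} gives (iii)$\Rightarrow$(i).
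\end{proof}

\section{Application to Initial Data with Two Frequencies}\label{s6}

In this section, we combine Theorem~\ref{T1} with the quantization of the acceleration.

\begin{proof}[Proof of Theorem~\ref{T2}]
The transfer matrix over an imaginary segment conjugates the cocycles on the tori $y$ and $y+s\omega$. For small $y$, it therefore suffices to study $\ell(E,\eta)=L(E,(0,\eta))$. Up to the factor $|\omega_1|/2\pi$, this is the exponent of the one-frequency cocycle given by first return to $\theta_1=0$. By \cite{Av1}, for real $E$ it is even, convex and piecewise linear in $\eta$, with slopes in $(|\omega_1|/2\pi)\Z$. Hence, if $\eta>0$ and
\begin{equation}\label{open}
\ell(E,\eta)<|\omega_1|\eta/(4\pi),
\end{equation}
then $\ell(E,\cdot)$ is constant on $[-\eta/2,\eta/2]$. If $E$ is in the spectrum, that constant is zero by Proposition~\ref{UH}.

Suppose that $\lambda_0V$ satisfies the pointwise condition of the theorem. Then \eqref{open} holds at each point of its spectrum, for some $\eta$. By upper semicontinuity, \eqref{open} is an open condition on $(E,\lambda)$. By \eqref{asym}, it holds with one fixed $\eta$ for all large $E$ and all $\lambda$ near $\lambda_0$. The spectrum moves by at most $|\lambda-\lambda_0|\|V\|_\infty$. By compactness, finitely many values of $\eta$ therefore serve for the whole spectrum of $H_{\lambda V}$, for all $\lambda$ near $\lambda_0$. So these potentials $\lambda V$ are subcritical. Subcriticality trivially implies the pointwise condition, and both claims now follow from Theorem~\ref{T1}.
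\end{proof}

\begin{thebibliography}{BBEIM}

\bibitem[Av1]{Av1} A. Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. 215 (2015).

\bibitem[Av2]{Av2} A. Avila, \emph{KAM, Lyapunov exponents and the spectral dichotomy for typical one-frequency Schr\"odinger operators}, preprint.

\bibitem[AS]{AS} J. Avron, B. Simon, \emph{Almost periodic Schr\"odinger operators II. The integrated density of states}, Duke Math. J. 50 (1983).

\bibitem[BBEIM]{BBEIM} E. Belokolos, A. Bobenko, V. Enol'skii, A. Its, V. Matveev, \emph{Algebro-Geometric Approach to Nonlinear Integrable Equations}, Springer, 1994.

\bibitem[BDGL]{BDGL} I. Binder, D. Damanik, M. Goldstein, M. Lukic, \emph{Almost periodicity in time of solutions of the KdV equation}, Duke Math. J. 167 (2018). Numbering follows the September 2015 version, arXiv:1509.07373.

\bibitem[BDGL2]{BDGL2} I. Binder, D. Damanik, M. Goldstein, M. Luki\'c, \emph{Comb domains of Schr\"odinger operators with small quasiperiodic potentials}, arXiv:2504.04200.

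\bibitem[BG]{BG} J. Bourgain, M. Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. 152 (2000).

\bibitem[CKV]{CKV} A. Chapouto, R. Killip, M. Vi\c san, \emph{Bounded solutions of KdV: uniqueness and the loss of almost periodicity}, arXiv:2209.07501.

\bibitem[DGL1]{DGL1} D. Damanik, M. Goldstein, M. Lukic, \emph{The spectrum of a Schr\"odinger operator with small quasi-periodic potential is homogeneous}, J. Spectr. Theory 6 (2016).

\bibitem[DGL2]{DGL2} D. Damanik, M. Goldstein, M. Lukic, \emph{The isospectral torus of quasi-periodic Schr\"odinger operators via periodic approximations}, Invent. Math. 207 (2017).

\bibitem[De]{De} P. Deift, \emph{Some open problems in random matrix theory and the theory of integrable systems}, Contemp. Math. 458 (2008).

\bibitem[EVY]{EVY} B. Eichinger, T. VandenBoom, P. Yuditskii, \emph{KdV hierarchy via Abelian coverings and operator identities}, Trans. Amer. Math. Soc. Ser. B 6 (2019).

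\bibitem[El]{El} G. El, \emph{The thermodynamic limit of the Whitham equations}, Phys. Lett. A 311 (2003).

\bibitem[FSW]{FSW} J. Fr\"ohlich, T. Spencer, P. Wittwer, \emph{Localization for a class of one dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. 132 (1990).

\bibitem[GS]{GS} M. Goldstein, W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).

\bibitem[J]{J} R. Johnson, \emph{Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients}, J. Differential Equations 61 (1986).

\bibitem[JM]{JM} R. Johnson, J. Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. 84 (1982).

\bibitem[Ko]{Ko} S. Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984.

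\bibitem[LS]{LS} Y. Last, B. Simon, \emph{Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Invent. Math. 135 (1999).

\bibitem[LYZZ]{LYZZ} M. Leguil, J. You, Z. Zhao, Q. Zhou, \emph{Asymptotics of spectral gaps of quasi-periodic Schr\"odinger operators}, arXiv:1712.04700.

\bibitem[LP]{LP} \emph{Failure of time almost periodicity for KdV and the defocusing cubic NLS with smooth limit-periodic initial data}, arXiv:2612.10534.

\bibitem[MT]{MT} H. McKean, E. Trubowitz, \emph{Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points}, Comm. Pure Appl. Math. 29 (1976).

\bibitem[RS]{RS} O. Regev, N. Stephens-Davidowitz, \emph{An inequality for Gaussians on lattices}, SIAM J. Discrete Math. 31 (2017).

\bibitem[SY]{SY} M. Sodin, P. Yuditskii, \emph{Almost periodic Sturm--Liouville operators with Cantor homogeneous spectrum}, Comment. Math. Helv. 70 (1995).

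\bibitem[W]{W} Y. Wang, \emph{Global well-posedness of the Korteweg--de Vries equation with smooth non-decaying initial data}, arXiv:2612.41665.

\end{thebibliography}

\end{document}
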